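\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{notations}{Notations}

\def\F{\mathbb{F}}
\def\C{\mathbb{C}}
\def\T{\mathbb{T}}
\def\cL{\mathcal{L}}
\def\cK{\mathcal{K}}
\def\cF{\mathcal{F}}
\def\fA{\mathfrak{A}}
\def\fB{\mathfrak{B}}
\def\fD{\mathfrak{D}}
\def\Log{\mathrm{Log}}
\def\Mat{\mathrm{Mat}}

\begin{document}

\title{Measures of algebraic independence for Carlitz logarithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A theorem of Papanikolas, recently reproved by Estienne with Mahler's method, says that linearly independent Carlitz logarithms $\lambda_1,\dots,\lambda_n$ of algebraic elements are algebraically independent. We prove that every nonzero polynomial $P$ of degree at most $D$ and logarithmic height at most $H$, with coefficients in a fixed global field, satisfies $\log|P(\lambda)|\geq -CD^n(H+D\log^2 (2D))$. This is best possible, up to the value of $C$, as soon as $H\geq D\log^2(2D)$. The estimate is uniform in the logarithms, and it involves the sum of the heights of their exponentials instead of the product. We also obtain a measure of simultaneous approximation, and a measure of algebraic independence for the periods of every rigid analytically trivial Anderson $t$-motive.
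\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $q$ be a power of a prime $p$, and let $k=\F_q(\theta)$ carry the absolute value at infinity, with $|\theta|=q$. We write $k_\infty$ for its completion, $\C_\infty$ for the completion of an algebraic closure of $k_\infty$, and $\overline{k}$ for the algebraic closure of $k$ in $\C_\infty$. The Carlitz exponential $\exp_C$ is the entire $\F_q$-linear function with derivative $1$ such that $\exp_C(\theta y)=\theta\exp_C(y)+\exp_C(y)^q$. It is an isometry of the disc $|y|<q^{q/(q-1)}$, with inverse
$$\Log_C(y)=\sum_{j\geq0}\frac{y^{q^j}}{(\theta-\theta^q)\cdots(\theta-\theta^{q^j})}.$$
Our starting point is the following result of \cite{Pa}.

\begin{thm}[Papanikolas]\label{Pap}
Let $\lambda_1,\dots,\lambda_n\in\C_\infty$ be linearly independent over $k$, with $\exp_C(\lambda_i)\in\overline{k}$ for all $i$. Then they are algebraically independent over $\overline k$.
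\end{thm}

The original proof rests on the criterion of Anderson, Brownawell and Papanikolas \cite{ABP}. L.~Denis \cite{De} had reached a special case by Mahler's method, and G.~Estienne \cite{Es} has extended that approach to the whole theorem, using work of Fernandes \cite{Fe} and of Adam and Denis. Related independence theorems are known for polylogarithms \cite{CY}, Drinfeld logarithms \cite{CP}, hyperderivatives \cite{MN} and finite places \cite{Ma}. All these results assert that certain numbers $P(\lambda)$ are nonzero. We ask how small they can be.

In positive characteristic there are transcendence measures for a single value of a Mahler function, due to Becker \cite{Be} and Denis (see the survey \cite{Pe}). There is also V.~Bosser's lower bound for linear forms in Drinfeld logarithms \cite{Bo}. As usual with Baker's method, it involves the product of the heights of the exponentials. In characteristic zero, Mahler's method gives measures of algebraic independence in which the logarithmic height of $P$ is multiplied by the best power of its degree. See \cite[Chapter 4]{Ni} and the recent theorem of Adamczewski and Faverjon \cite{AF}. In those measures the functions and the point are fixed.

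For a finite set $S\subset\overline k$, let $h(S)$ be the absolute logarithmic Weil height of the projective point $(1:S)$, normalized by $h(\theta)=1$. It is at most the sum of the heights of the elements of $S$. The height $h(P)$ of a polynomial is that of its set of coefficients, so $h(P)=\deg_\theta P$ if these lie in $\F_q[\theta]$. Real logarithms are taken in base $2$, and $D$ always denotes a positive integer. Our main result is the following.

\begin{thm}\label{A}
Let $n\geq1$ and $\rho\geq 1$. There is a constant $C=C(q,n,\rho)$ with the following property. Let $\lambda_1,\dots,\lambda_n\in\C_\infty$ be linearly independent over $k$, with $|\lambda_i|\leq\rho$. Let $S\subset\overline k$ be a finite set containing every $\exp_C(\lambda_i)$, and put
$$\delta=[k(S):k],\qquad h_0=\max\{1,h(S)\}.$$
Then every nonzero $P\in k(S)[X_1,\dots,X_n]$ of total degree at most $D$ satisfies
$$\log|P(\lambda_1,\dots,\lambda_n)|\geq-C\,\delta D^n\Big(h(P)+\delta h_0D\log(2D)\log(2\delta h_0D)\Big).$$
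\end{thm}

For fixed logarithms, the box principle shows that this is optimal up to a constant factor in the range $h(P)\geq D\log^2(2D)$ (Proposition \ref{box}). It also shows that the infimum of the exponents $\omega$ such that $-\log|P(\lambda)|\ll(D+h(P))^\omega$ is exactly $n+1$. The example $\lambda_1=\Log_C(\theta^{-h_0})$, $P=X_1$, shows that the dependence on $h_0$ is optimal up to the logarithm. Taking $D=1$ gives:

\begin{cor}\label{linear}
In the situation of Theorem \ref{A}, let $\beta_0,\dots,\beta_n\in S$ be not all zero. Then
$$\log|\beta_0+\beta_1\lambda_1+\dots+\beta_n\lambda_n|\geq-2C\,\delta^2h_0\log(2\delta h_0).$$
\end{cor}

The exponent of $\delta$ drops when all the logarithms are approximated at once.

\begin{thm}\label{B}
In the situation of Theorem \ref{A}, let $\beta_1,\dots,\beta_n\in S$ and $\varepsilon>0$. Let $e_0$ be the ramification index of $k(S)/k$ at the place defined by $|\cdot|$ (so $e_0=1$ if $S\subset k_\infty$). Then
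$$\log\max_i|\lambda_i-\beta_i|\geq-C'\,\delta^{1+1/n}h_0\,(\delta h_0)^\varepsilon,$$
where $C'$ depends only on $q,n,\rho,e_0,\varepsilon$.
\end{thm}

For complex logarithms, Waldschmidt \cite[Conjectures 1 and 2]{Wa} conjectured bounds of order $\delta^2h_0$ and $\delta^{1+1/n}h_0$ for these two problems. The last two statements reach these orders for the Carlitz module, up to a logarithm and up to $(\delta h_0)^\varepsilon$ respectively.

The method applies to all systems of the kind considered in \cite{ABP}. Let $\sigma$ act on $\C_\infty[\![t]\!]$ by raising the coefficients to the $q$-th power.

\begin{thm}\label{C}
Let $\Phi\in\Mat_m(\overline k[t])$ have determinant $c(t-\theta)^r$, with $c\in\overline k^\times$ and $r\geq0$. Let $\psi\in\C_\infty[\![t]\!]^m$ converge for $|t|\leq1$ and satisfy $\sigma^{-1}\psi=\Phi\psi$, so that $\psi$ is entire. Suppose that $\overline k(t)(\psi)$ has transcendence degree $d\geq1$ over $\overline k(t)$. Fix $y_1,\dots,y_n$ in the field $\overline k(\psi(\theta))$, and a finite extension $K_0\subset\overline k$ of $k$. Then there is a constant $C''$ such that
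$$\log|P(y_1,\dots,y_n)|\geq-C''D^d\big(h(P)+D\log^2(2D)\big)$$
for every $P\in K_0[X_1,\dots,X_n]$ of degree at most $D$ with $P(y_1,\dots,y_n)\neq0$.
\end{thm}

By \cite{ABP,Pa}, $d$ is also the transcendence degree of $\overline k(\psi(\theta))$ over $\overline k$. The theorem covers Carlitz zeta values and polylogarithms \cite{CY}, multizeta values \cite{AT}, and periods and logarithms of Drinfeld $\F_q[t]$-modules \cite{CP}.

One would like to have Theorem \ref{A} without its two logarithmic factors, and Theorem \ref{B} without $\varepsilon$ and $e_0$. We do not prove these statements, and we do not study how the constants depend on $n$ and $\rho$. Removing the logarithm from Corollary \ref{linear} is akin to removing the $\log\log a$ from Mahler's inequality $\|\log_e a\|\geq a^{-40\log\log a}$, a problem discussed in \cite{Wa}.

In place of Philippon's criterion \cite{Ph}, which is used in \cite{Fe,Es}, we use a quantitative criterion whose proof is an elementary count of valuations. Let $\cK/F$ be a function field of one variable and genus $g$. Let $w$ be a place of degree one, with normalized valuation $v$ and completion $\cK_w$. For a polynomial $P$ over $\cK$, let $\fD(P)$ be the least effective divisor whose Riemann--Roch space $\cL(\fD(P))$ contains the coefficients of $P$, and put $H_\cK(P)=\deg\fD(P)$. We say that $x\in\cK_w^m$ has \emph{type} $(d,\gamma)$ if
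$$\dim_F\{P(x):\ \deg P\leq N,\ \fD(P)\leq\fD\}\leq\gamma N^d(\deg\fD+N)$$
for all integers $N\geq1$ and all effective divisors $\fD$. Every $x\in\cK_w^m$ has type $(m,2^m)$.

\begin{thm}\label{crit}
Let $d,\gamma,\kappa$ be positive integers, let $x\in\cK_w^m$ have type $(d,\gamma)$, and let $\tau:[1,\infty)\to[g+1,\infty)$ be non-decreasing. Suppose that for every $N=q^l$ with $l\geq1$, and every integer $Y\geq\tau(N)$, some $R\in\cK[X_1,\dots,X_m]$ satisfies
$$\deg R\leq\kappa N,\qquad H_\cK(R)\leq\kappa NY,\qquad \kappa^{-1}N^{d+1}Y\leq v(R(x))\leq N^{d+1}Y.$$
Then every $P\in\cK[X_1,\dots,X_m]$ of degree at most $D$ with $P(x)\neq0$ satisfies
$$v(P(x))\leq cD^d\big(H_\cK(P)+D\,\tau(cD)\big),$$
where $c\geq1$ depends only on $q,d,\gamma,\kappa$.
\end{thm}

This theorem is proved in the appendix. We apply it twice: over a field $K(t)$, to obtain a uniform multiplicity estimate for functions, and then over $K$, to their values. The functions are the deformations of the logarithm used in \cite{De,Pa}. We expand them in a local parameter, as Estienne does following Adam and Denis. The coefficients of these expansions have degree in $t$ growing only logarithmically, which reflects the fact, exploited in \cite{ABP}, that the solutions are entire in $t$. Few iterations of the functional equation are therefore needed before the first term of an auxiliary function dominates. Finally, we replace monomials by products indexed by base $q$ digits. These are modelled on Carlitz's digit bases, and they save a factor in the heights as Fel'dman's polynomials do in the classical theory.

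\section{Lower bounds for polynomials in logarithms}

\begin{notations}\leavevmode
\begin{itemize}
\item $\F=\overline{\F_q}$, and $K\subset\overline k$ is a finite extension of $\F(\theta)$, of genus $g$. Thus $H_K(P)=[K:\F(\theta)]\,h(P)$.
\item $w$ is the place of $K$ defined by $|\cdot|$, $z\in K$ is a uniformizer, and $v$ is the valuation of $K_w=\F(\!(z)\!)$ with $v(z)=1$.
\item $e=-v(\theta)\geq1$, so that $|y|=q^{-v(y)/e}$ on $K_w$.
\item $K(t)$ is viewed as a function field over $\F(t)$. This extension of constants preserves the genus and the degrees of divisors. Its completion at $w$ is $\F(t)(\!(z)\!)$, whose valuation is still written $v$.
\item $\T=\F[t](\!(z)\!)$ is the ring of Laurent series in $z$ with coefficients in $\F[t]$. It is also the ring of series in $K_w[\![t]\!]$ converging for $|t|\leq1$.
\item For $\F$-subspaces $W,W'$ of $K$, $WW'$ is the span of the products of their elements. Powers $W^j$ are understood in this sense.
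\end{itemize}
\end{notations}

The map $\sigma$ preserves $\T$ and extends to its field of fractions. For $G\in\T$ and $\nu\geq i\geq0$ we have
\begin{equation}\label{frob}
v(\sigma G)=q\,v(G),\qquad \sigma^\nu\big(G(t^{q^i})\big)=(\sigma^{\nu-i}G)^{q^i}.
\end{equation}

\subsection{The interpolation functions}

We say that $G\in\T$ has \emph{growth} $s$ if
$$G=\sum_{a\geq0}G_a(t)z^a\quad\text{with}\quad\deg G_a\leq s\log(a+2)\quad\text{for all } a.$$
Such a series converges at every $t\in\C_\infty$. Growths add under multiplication, and $G(t^{q^i})$ has growth $q^is$.

For $u\in K$ with $|u|\leq1$, put
$$\Omega=\prod_{i\geq1}\Big(1-\frac{t}{\theta^{q^i}}\Big),\qquad G_u=\sum_{j\geq0}\frac{u^{q^j}}{(t-\theta^q)\cdots(t-\theta^{q^j})}.$$
The series $\Omega^{\pm1}$ and $G_u$ lie in $\T$ and converge for $|t|\leq|\theta|$.

\begin{lm}\label{Gu}
We have $G_u(\theta)=\Log_C(u)$ and $\sigma G_u=(t-\theta^q)(G_u-u)$. The series $\Omega$ and $\Omega G_u$ have growth $1$.
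\end{lm}

\begin{proof}
The two identities are read off from the definition. Moreover,
$$\Omega G_u=\sum_{j\geq0}(-1)^ju^{q^j}\theta^{-(q+\dots+q^j)}\prod_{i>j}\Big(1-\frac t{\theta^{q^i}}\Big).$$
In this series and in $\Omega$, the constant term has valuation at least $0$. For $b\geq1$, each contribution to the coefficient of $t^b$ contains a factor $\theta^{-q^i}$ with $i\geq b$, so it has valuation at least $q^b$. Hence $t^bz^a$ occurs only if $a\geq0$ and $b\leq\log(a+2)$.
\end{proof}

\subsection{The Mahler system}

\begin{defn}\label{adm}
Let $0\leq r\leq s$ be integers with $s\geq1$, and let $\fA$ be an effective divisor of $K$ with $\theta\in\cL(\fA)$. A column $f=(f_0,\dots,f_m)^T\in\T^{m+1}$ with $f_0=1$ is \emph{admissible} for $(r,s,\fA)$ if:
\begin{enumerate}
\item $(1-t/\theta^q)^r\,\sigma f=Mf$, where $M\in\Mat_{m+1}(K[t])$ has nonzero determinant, and its entries have degree at most $s$ and coefficients in $\cL(\fA)$;
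\item $\Omega^rf_j$ has growth $s$ for $0\leq j\leq m$.
\end{enumerate}
\end{defn}

Until the end of \S\ref{secmain} we fix an admissible $f$. By (2) it converges for $|t|\leq|\theta|$, and we put $x=(f_1(\theta),\dots,f_m(\theta))$. Let $d$ be the transcendence degree of $\cF=K(t)(f)$ over $K(t)$. We assume that $d\geq1$, and that both $(f_1,\dots,f_m)$ over $K(t)$ and $x$ over $K$ have type $(d,\gamma)$. We put
$$\Lambda=\deg\fA+g+1\geq2.$$
\emph{Until the end of \S\ref{secmain}, the constants $c_0,c_1$ and those implied by $\ll$ depend only on $q,d,s,\gamma$.}

Put $\Delta_\nu=\prod_{i=1}^\nu(1-t/\theta^{q^i})^r$. Iteration of (1) gives
\begin{equation}\label{iter}
\Delta_\nu\,\sigma^\nu f=(\sigma^{\nu-1}M)\cdots(\sigma M)Mf\qquad(\nu\geq1).
\end{equation}
We write the $j$-th entry of the right side as $\ell_{\nu,j}(t,f_1,\dots,f_m)$, where $\ell_{\nu,j}\in K[t,X_1,\dots,X_m]$ has degree at most $1$ in $X$ and at most $s\nu$ in $t$.

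The pair $(t,z)$ is a $p$-basis of $K(t)$. It remains $p$-independent in $\F(t)(\!(z)\!)$, whose subfield of $p$-th powers is $\F(t^p)(\!(z^p)\!)$. By Mac Lane's criterion $\cF/K(t)$ is separable. After renumbering, we may thus assume that $f_1,\dots,f_d$ is a separating transcendence basis.

\subsection{Auxiliary functions}

Let $l\geq1$ and $N=q^l$. For $\alpha\in\{0,\dots,N-1\}^d$, write $\alpha_j=\sum_{i=0}^{l-1}\alpha_{ij}q^i$ in base $q$ and set
$$f^{[\alpha]}=\prod_{i=0}^{l-1}\prod_{j=1}^df_j(t^{q^i})^{\alpha_{ij}}.$$
By \eqref{frob},
\begin{equation}\label{digit}
\sigma^\nu f^{[\alpha]}=\prod_{i=0}^{l-1}\prod_{j=1}^d(\sigma^{\nu-i}f_j)^{q^i\alpha_{ij}}\qquad(\nu\geq l).
\end{equation}

\begin{lm}\label{indep}
The $N^d$ series $f^{[\alpha]}$ are linearly independent over $K(t)$.
\end{lm}

\begin{proof}
The matrix in \eqref{iter} is invertible over $K(t)$, so $\cF=K(t)(\sigma^\nu f)$ for all $\nu\geq1$. Each $\sigma^\nu f_j$ is separable algebraic over $K(t)(\sigma^\nu f_1,\dots,\sigma^\nu f_d)$. Hence $\sigma^\nu f_1,\dots,\sigma^\nu f_d$ is again a separating transcendence basis of $\cF/K(t)$.

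Let $\cF_i$ be the field generated over $K(t)$ by the $q^i$-th powers of the elements of $\cF$. Since $\cF/K(t)$ is separably generated, $[\cF:\cF_l]=N^d$. For any separating transcendence basis $y_1,\dots,y_d$ we have $\cF=\cF_1(y_1,\dots,y_d)$. Thus the products $\prod_jy_j^{q^ia_j}$ with $0\leq a_j<q$ span $\cF_i$ over $\cF_{i+1}$. At step $i$ we choose $y_j=\sigma^{l-i}f_j$. By \eqref{digit}, the $N^d$ elements $\sigma^lf^{[\alpha]}$ then span $\cF$ over $\cF_l$, so they form a basis. Applying $\sigma^l$ to a linear relation among the $f^{[\alpha]}$ shows that the relation is trivial.
\end{proof}

Let $\fD$ be an effective divisor of $K$, and $B$ a positive integer. An \emph{auxiliary function with data} $(l,\fD,B)$ is a sum
$$E=\sum_\alpha c_\alpha(t)f^{[\alpha]},$$
where the polynomials $c_\alpha$ have degree less than $B$ and coefficients in $\cL(\fD)$. To these data we attach the number
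$$T=\deg\fD+l\deg\fA.$$

\begin{lm}\label{twist}
Let $E$ be as above, $\nu\geq l$ and $Q=q^\nu$. There are a finite product $\Theta$ of factors $1-t/\theta^{q^i}$ with $i\geq1$, and a polynomial $R_{E,\nu}\in K[t,X_1,\dots,X_m]$, such that
$$R_{E,\nu}(t,f_1,\dots,f_m)=\Theta\,\sigma^\nu E,\qquad\deg_XR_{E,\nu}\leq dN,\qquad H_{K(t)}(R_{E,\nu})\leq dqQT.$$
The map $E\mapsto R_{E,\nu}$ is additive, and $R_{aE,\nu}=a^QR_{E,\nu}$ for $a\in\F$.

Suppose also that $B\leq Q$. Let $W_0\subset K$ be a subspace containing the coefficients of the $c_\alpha$, and $W\subset K$ a subspace containing $1$, $\theta$ and the coefficients of the entries of $M$. Then the coefficients of $R_{E,\nu}(\theta,X)$ lie in $W_0^QW^{3sdqlQ}$. In particular $H_K(R_{E,\nu}(\theta,X))\leq3sdqQT$.
\end{lm}

\begin{proof}
Take $\Theta=\prod_{i=0}^{l-1}\Delta_{\nu-i}^{d(q-1)q^i}$ and
$$R_{E,\nu}=\sum_\alpha(\sigma^\nu c_\alpha)\prod_{i=0}^{l-1}\prod_{j=1}^d\Big(\ell_{\nu-i,j}^{\,\alpha_{ij}}\;\ell_{\nu-i,0}^{\,q-1-\alpha_{ij}}\Big)^{q^i}.$$
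The identity follows from \eqref{iter} and \eqref{digit}, and the degree in $X$ is at most $d(N-1)$.

By \eqref{iter}, the coefficients of $\ell_{\nu-i,j}$ lie in $W^{q^{\nu-i}}$. Hence $\ell_{\nu-i,j}^{q^i}$ has coefficients in $W^Q$, and its degree in $t$ is at most $s(\nu-i)q^i\leq sQ$. Each product above has $d(q-1)l$ such factors. Therefore $R_{E,\nu}$ has coefficients in $W_0^QW^{dqlQ}$ and degree in $t$ at most $B+sdqlQ$. Since $\theta\in W$, this gives the assertion on $R_{E,\nu}(\theta,X)$. Both height bounds follow on taking $W_0=\cL(\fD)$ and $W=\cL(\fA)$.
\end{proof}

Put $\Xi=\prod_{i=0}^{l-1}\Omega(t^{q^i})^{rd(q-1)}$, so that $v(\Xi)=0$. Condition (2) of Definition \ref{adm} shows that $\Xi f^{[\alpha]}$ has growth $sdN$. If $b$ is the multiplicity of $w$ in $\fD$, it follows that
\begin{equation}\label{expand}
\Xi E=\sum_{a\geq-b}E_a(t)z^a,\qquad\deg E_a<B+sdN\log(a+b+2).
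\end{equation}

\begin{lm}\label{siegel}
For each $l\geq1$ there is a nonzero auxiliary function $E^{(l)}$, with data $(l,\fD,B)$, such that
$$T\leq3l\Lambda,\qquad B\ll N\log(2\Lambda N),\qquad\mu_l:=v(E^{(l)})\geq\tfrac12N^dl\Lambda\geq2.$$
\end{lm}

\begin{proof}
Choose $\fD$ effective of degree $l\Lambda+g$, with $w$ outside its support. Then $\dim\cL(\fD)\geq l\Lambda+1$. Put $\mu=\lceil N^dl\Lambda/2\rceil$ and $B=\lceil sdN\log(\mu+1)\rceil$. By \eqref{expand} with $b=0$, the condition $v(E)\geq\mu$ amounts to at most $2B\mu\leq B(N^dl\Lambda+1)$ linear equations over $\F$. There are at least $BN^d(l\Lambda+1)$ unknowns, so there is a nontrivial solution. The resulting function is nonzero by Lemma \ref{indep}.
\end{proof}

\subsection{The main result}\label{secmain}

We begin with a uniform counterpart of Nishioka's multiplicity estimate \cite[Chapter 4]{Ni}. As in her work, it comes from iterating the functional equation. Its constant does not depend on the genus of $K$.

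\begin{prop}\label{zero}
Every nonzero auxiliary function $E$ satisfies $v(E)\ll N^dT$.
\end{prop}

\begin{proof}
We check the hypothesis of Theorem \ref{crit} for the point $(f_1,\dots,f_m)$ over $K(t)$, with
$$\tau(X)=g+1+\sum_{l\geq1,\ q^l\leq X}\mu_l.$$
Let $N=q^l$ and $Y\geq\tau(N)$. Define $Q=q^\nu$, with $\nu\in\mathbb Z$, by
\begin{equation}\label{window}
q^{-1}N^{d+1}Y<Q\mu_l\leq N^{d+1}Y.
\end{equation}
By Lemma \ref{siegel}, this implies
\begin{equation}\label{cost}
Ql\Lambda\leq2NY.
\end{equation}
Since $Y\geq\mu_l$, we have $\nu\geq l$. The polynomial $R_{E^{(l)},\nu}$ has degree at most $dN$ and height at most $3dqQl\Lambda\leq6dqNY$. Its value at $(f_1,\dots,f_m)$ has valuation $Q\mu_l$, because $v(\Theta)=0$. So the hypothesis holds with $\kappa=6dq$.

Now let $E\neq0$ have arbitrary data $(l,\fD,B)$. Theorem \ref{crit}, applied to $R_{E,\nu}$, gives
$$q^\nu v(E)\leq c(dN)^d\big(dq^{\nu+1}T+dN\tau(cdN)\big)\qquad(\nu\geq l).$$
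Divide by $q^\nu$ and let $\nu$ tend to infinity. The term containing $\tau$ disappears, and the proposition follows.
\end{proof}

The next lemma tells us how many iterations suffice before putting $t=\theta$.

\begin{lm}\label{special}
There is a constant $c_0\geq1$ with the following property. Let $E\neq0$ have data $(l,\fD,B)$, put $\mu=v(E)$, and suppose that
\begin{equation}\label{large}
Q=q^\nu\geq e\big(B+c_0N\log(2NT)\big).
\end{equation}
Then $\nu\geq l$, $B\leq Q$, and $(\mu-1)Q<v\big(R_{E,\nu}(\theta,x)\big)\leq\mu Q$.
\end{lm}

\begin{proof}
The first two assertions are clear. In \eqref{expand}, the first nonzero term has index $\mu$, and $0\leq\mu+b\ll N^dT$ by Proposition \ref{zero}. Choose $c_0$ so that
$$sd\big(\log(\mu+b+2)+1\big)\leq c_0\log(2NT).$$
For $a\geq\mu$ we have $\log(a+b+2)\leq\log(\mu+b+2)+a-\mu$. Hence \eqref{expand} and \eqref{large} give
$$e\deg E_a<\max\{1,a-\mu\}\,Q.$$
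Consider the convergent series
$$\big(\sigma^\nu(\Xi E)\big)(\theta)=\sum_{a\geq\mu}(\sigma^\nu E_a)(\theta)\,z^{aQ}.$$
As $\sigma^\nu E_a\in\F[t]$, the term of index $a$, if nonzero, has valuation $aQ-e\deg E_a$. This lies in $((\mu-1)Q,\mu Q]$ for $a=\mu$, and exceeds $\mu Q$ for $a>\mu$. The sum therefore has the valuation of its first term.

It remains to put $t=\theta$ in the identity $(\sigma^\nu\Xi)\,R_{E,\nu}(t,f_1,\dots,f_m)=\Theta\,\sigma^\nu(\Xi E)$. By \eqref{frob}, both $\sigma^\nu\Xi$ and $\Theta$ are convergent products of factors $1-t/\theta^{q^i}$ with $i\geq1$. Their values at $\theta$ thus have valuation $0$.
\end{proof}

\begin{thm}\label{main}
Every $P\in K[X_1,\dots,X_m]$ of degree at most $D$ with $P(x)\neq0$ satisfies
$$-\log|P(x)|\ll D^d\big(H_K(P)+\Lambda D\log(2D)\log(2\Lambda D)\big).$$
\end{thm}

\begin{proof}
We apply Theorem \ref{crit} to $x$ over $K$, with
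$$\tau(X)=c_1e\Lambda\log(2X)\log(2\Lambda X)$$
for a large constant $c_1$. Let $N=q^l$ and $Y\geq\tau(N)$, and define $Q=q^\nu$ by \eqref{window}. Proposition \ref{zero} gives $\mu_l\ll N^dl\Lambda$. Since $l\leq\log(2N)$, we obtain
$$Q\gg\frac{NY}{l\Lambda}\geq c_1eN\log(2\Lambda N),$$
where the implied constant does not depend on $c_1$. In view of Lemma \ref{siegel}, we can therefore fix $c_1$ so that \eqref{large} holds for $E^{(l)}$.

Put $R=R_{E^{(l)},\nu}(\theta,X)$. By Lemma \ref{twist} and \eqref{cost}, $\deg R\leq dN$ and $H_K(R)\leq18sdqNY$. By Lemma \ref{special}, \eqref{window} and the inequality $\mu_l\geq2$,
$$(2q)^{-1}N^{d+1}Y\leq v(R(x))\leq N^{d+1}Y.$$
So Theorem \ref{crit} applies with $\kappa=18sdq$, and yields
$$v(P(x))\ll D^d\big(H_K(P)+e\Lambda D\log(2D)\log(2\Lambda D)\big).$$
We conclude by dividing by $e\geq1$.
\end{proof}

\subsection{Application to Carlitz logarithms}

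\begin{proof}[Proof of Theorem \ref{A}]
Here the implied constants depend on $q,n,\rho$. Let $r_0\geq0$ be the least integer with $q^{r_0}\geq\rho$, and put
$$x_i=\theta^{-r_0}\lambda_i,\qquad u_i=\exp_C(x_i),\qquad K=\F(\theta,S,u_1,\dots,u_n).$$
Then $|u_i|\leq1$ and $x_i=\Log_C(u_i)$. The $r_0$-th iterate of $y\mapsto y^q+\theta y$ sends $u_i$ to $\exp_C(\lambda_i)$. Hence $\delta':=[K:\F(\theta)]\leq q^{nr_0}\delta$.

Let $\fB$ be the least effective divisor of $K$ with $S\cup\{\theta,\theta^{-1}\}\subset\cL(\fB)$. Its degree is at most $\delta'(h_0+2)$. If, at some place, $y$ has a pole of order greater than $\fB$ allows, then so has $y^q+\theta y$, because $y^q$ is the dominant term there. Hence $u_i\in\cL(\fB)$.

Next we bound the genus. Since $\F(\theta)$ has degree $p$ over its subfield of $p$-th powers, the extension $K/\F(\theta)$ is simple, and so has finitely many intermediate fields. The space $\cL(\fB)$ generates $K$ and $\F$ is infinite, so $K=\F(\theta,y)$ for some $y\in\cL(\fB)$. Riemann's inequality \cite[Corollary 3.11.4]{St} states that $g\leq([K:\F(\theta)]-1)([K:\F(y)]-1)$ if $y\notin\F$. If $y\in\F$, then $g=0$. In both cases $g\leq\delta'\deg\fB$.

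Take $f=(1,G_{u_1},\dots,G_{u_n})^T$. By Lemma \ref{Gu},
\begin{equation}\label{carlitz}
(1-t/\theta^q)\,\sigma f_i=(-\theta^q+2t-\theta^{-q}t^2)(f_i-u_if_0)\qquad(1\leq i\leq n).
\end{equation}
Together with $\sigma f_0=f_0$ and the growth estimate of that lemma, this shows that $f$ is admissible for $r=1$, $s=2$ and $\fA=(q+1)\fB$. Thus $\Lambda\ll\delta^2h_0$.

By Theorem \ref{Pap}, the values $f_i(\theta)=x_i$ are algebraically independent over $K$. An algebraic relation among $f_1,\dots,f_n$ over $K[t]$, divided by a suitable power of $t-\theta$, would specialize to a nontrivial relation among the $x_i$. Hence $d=m=n$, and we may take $\gamma=2^n$.

Now apply Theorem \ref{main} to $P(\theta^{r_0}X_1,\dots,\theta^{r_0}X_n)$. Its value at $x$ is $P(\lambda)\neq0$, and its height over $K$ is at most $\delta'(h(P)+r_0D)$. This gives the stated bound.
\end{proof}

\begin{prop}\label{box}
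Fix $\lambda_1,\dots,\lambda_n$ as in Theorem \ref{A}. There is $c>0$ such that, for all integers $H\geq D\geq1/c$, some nonzero $P\in\F_q[\theta][X_1,\dots,X_n]$ satisfies
$$\deg_X P\leq D,\qquad h(P)\leq H,\qquad\log|P(\lambda)|\leq-cD^nH.$$
\end{prop}

\begin{proof}
The $\lambda_i$ lie in $L=k_\infty(u_1,\dots,u_n)$, a finite extension of $k_\infty$. The polynomials with the given bounds on degree and height form an $\F_q$-space of dimension $\binom{D+n}n(H+1)$. Their values lie in the ball of $L$ of radius $q^{H+r_0D}$. For an integer $U\geq0$, the quotient of this ball by the ball of radius $q^{-U}$ has dimension $[L:k_\infty](H+r_0D+U)$. For $D$ large and $U=\lfloor D^nH/(2\,n!\,[L:k_\infty])\rfloor$, the second dimension is the smaller one. So some nonzero $P$ satisfies $|P(\lambda)|\leq q^{-U}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
We keep the notation of the proof of Theorem \ref{A}, and let constants depend on $q,n,\rho,e_0,\varepsilon$. We have $e\leq q^{nr_0}e_0\ll1$. We use $h_0$ only as an upper bound for $h(S)$. After increasing it by a bounded amount, we may assume that it is an integer and that $Z=\delta h_0$ is as large as we need. Put $\xi_i=\theta^{-r_0}\beta_i$ and $U=\min_iv(x_i-\xi_i)$. We must bound $U$ from above, so we may assume that $U\geq0$. Then $|\xi_i|\leq1$.

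Let $W$ be the $\F$-span of the $\theta^j$ with $-h_0\leq j\leq1$, of the $\xi_i$, and of the coefficients of the entries of $M$. Then $\dim W\geq h_0$, and $v\geq-qe$ on $W$ by \eqref{carlitz}. We enlarge $\fA$ so that $W\subset\cL(\fA)$, keeping $\deg\fA\ll Z$. There is thus a constant $c_2$ such that $\dim W^A\leq c_2AZ$ for all $A\geq1$.

Fix $0<\eta<1$ with $(n+5)\eta\leq\varepsilon$. Let $N=q^l$ be the least power of $q$ with $N\geq Z^\eta$, and $Q=q^\nu$ the least power of $q$ with $Q\geq N^{1+\eta}$. Put
$$B=\lfloor Q/(2e)\rfloor,\qquad\Gamma=8nqlQ,\qquad n'=n/(1+2\eta).$$
We have $N^nB\gg Q^{1+n/(1+\eta)}$ and $\Gamma\ll Q\log Q$. Hence $N^nB\geq\Gamma^{1+n'}$ for $Z$ large.

If $\dim W^{\Gamma^{j+1}}\geq N^nB\dim W^{\Gamma^j}$ for all $0\leq j<J$, then $h_0\Gamma^{J(1+n')}\leq c_2\Gamma^JZ$, that is, $\Gamma^J\leq(c_2\delta)^{1/n'}$. Consequently there is a positive integer $A$ such that
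\begin{equation}\label{slow}
A\leq(c_2\delta)^{1/n'},\qquad\dim W^{\Gamma A}<N^nB\dim W^A.
\end{equation}

Consider the auxiliary functions with data $(l,A\fA,B)$ whose polynomials $c_\alpha$ have coefficients in $W^A$. By Lemma \ref{indep}, they form an $\F$-space of dimension $N^nB\dim W^A$. By Lemma \ref{twist}, the map $E\mapsto R_{E,\nu}(\theta,\xi)$ is semilinear for an automorphism of $\F$, and takes its values in
$$W^{AQ+6nqlQ+nN}\subset W^{\Gamma A}.$$
By \eqref{slow}, its kernel contains some $E\neq0$. The coefficients of $R_{E,\nu}(\theta,X)$ lie in $W^{\Gamma A}$, so
$$v\big(R_{E,\nu}(\theta,x)\big)=v\big(R_{E,\nu}(\theta,x)-R_{E,\nu}(\theta,\xi)\big)\geq U-qe\Gamma A.$$

For this $E$ we have $T\ll AlZ$, whence $\log(2NT)\ll\log Z$. Since $eB\leq Q/2$ and $Q/N\geq Z^{\eta^2}$, condition \eqref{large} holds for $Z$ large. Lemma \ref{special} and Proposition \ref{zero} then give
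$$v\big(R_{E,\nu}(\theta,x)\big)\leq Q\,v(E)\ll QN^nAlZ.$$
Finally, $QN^n\ll Z^{(n+2)\eta}$, $l\ll Z^\eta$ and $A\ll\delta^{1/n}Z^{2\eta}$. Comparing the two estimates, we get
$$U\ll QN^nAlZ\ll\delta^{1/n}Z^{1+\varepsilon}.\qedhere$$
\end{proof}

\subsection{Application to periods of $t$-motives}

\begin{proof}[Proof of Theorem \ref{C}]
Write $\psi=\sum_{b\geq0}\psi_bt^b$, and use the maximum norm on vectors. After multiplying $\psi$ by a power of $\theta$, and $\Phi$ by the corresponding constant, we may assume that $|\psi_b|\leq1$ for all $b$. Write $\sigma\Phi=\sum_{i=0}^{r_1}\Phi_it^i$ with $r_1\geq1$. The equation $\psi=(\sigma\Phi)\sigma\psi$ reads
\begin{equation}\label{rec}
\psi_b=\Phi_0\,\sigma\psi_b+\chi_b,\qquad\chi_b=\sum_{1\leq i\leq\min(b,r_1)}\Phi_i\,\sigma\psi_{b-i}.
\end{equation}
As a polynomial system in $\psi_b$, this has Jacobian matrix the identity, and hence finitely many solutions. By induction, every $\psi_b$ has entries in $\overline k$.

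Let $\rho_1\geq1$ bound the absolute values of the entries of the $\Phi_i$, and put $m_b=\rho_1^{1/(q-1)}\sup_{j\geq b}|\psi_j|$. Then $m_b\to0$, and $m_{b+r_1}\leq m_b^q$ by \eqref{rec}. Choose $b_0$ with $m_{b_0}\leq1/2$. We obtain
\begin{equation}\label{decay}
|\psi_b|\leq2^{-q^j}\qquad(j\geq0,\ b\geq b_0+jr_1).
\end{equation}
For $b\geq b_0$, the iterates of $\psi_b$ under the additive map $\Phi_0\sigma$ tend to $0$. Thus \eqref{rec} gives $\psi_b=\sum_{j\geq0}(\Phi_0\sigma)^j\chi_b$.

Put $x=\psi(\theta)$, and write $y_i=P_i(x)/P_0(x)$ with polynomials $P_0,\dots,P_n$ over $\overline k$ and $P_0(x)\neq0$. Choose $K$ containing $K_0$, the coefficients of the $P_i$, the entries of the $\Phi_i$, and those of the $\psi_b$ with $b<b_0$. By induction, all the $\psi_b$ have entries in $K_w$, so $\psi\in\T^m$. By \eqref{decay}, the entries of $\psi$ have finite growth. Since $\det\sigma\Phi=c^q(t-\theta^q)^r$, we have $(1-t/\theta^q)^r\sigma\psi=M'\psi$, where $M'$ is a constant multiple of the adjugate of $\sigma\Phi$. Therefore $f=(1,\psi)$ is admissible for suitable $s$ and $\fA$.

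Specializing relations at $t=\theta$, as in the proof of Theorem \ref{A}, shows that $K(x)$ has transcendence degree at most $d$ over $K$. By Lemma \ref{type} below, $\psi$ and $x$ have type $(d,\gamma)$ for some $\gamma$. Now apply Theorem \ref{main} to the polynomial $P_0^DP(P_1/P_0,\dots,P_n/P_0)$. It has degree $O(D)$ and height $O(h(P)+D)$, and its value at $x$ is $P_0(x)^DP(y_1,\dots,y_n)$. The theorem follows.
\end{proof}

\section{Appendix: Proof of Theorem \ref{crit}}

We return to an arbitrary function field $\cK/F$ with a place $w$ of degree one.

\subsection{A preliminary lemma}

The following lemma shows that the hypothesis on the type can always be met.

\begin{lm}\label{type}
If $x\in\cK_w^m$ and $\cK(x)$ has transcendence degree at most $d$ over $\cK$, then $x$ has type $(d,\gamma)$ for some $\gamma$.
\end{lm}

\begin{proof}
By Noether normalization, $\cK[x]$ is generated as a module by elements $b_1=1,b_2,\dots,b_J$ over a subring $\cK[y_1,\dots,y_{d'}]$ with $d'\leq d$. Write each $x_ib_j$ as a combination of $b_1,\dots,b_J$ whose coefficients are polynomials in $y$. Let these finitely many polynomials have degree at most $D_0$ and coefficients in $\cL(\fD_0)$, with $\fD_0$ effective. By induction, a monomial of degree at most $N$ in $x$ is a combination of the $b_j$ whose coefficients are polynomials in $y$ of degree at most $D_0N$, with coefficients in $\cL(N\fD_0)$. The dimension to be bounded is therefore at most $J(D_0N+1)^d(\deg\fD+N\deg\fD_0+1)$.
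\end{proof}

\subsection{Proof of the criterion}

We first build polynomials whose values have valuations filling a long interval. If $P(x)$ were too small, multiplying them by powers of $P$ would produce too many linearly independent elements.

Fix $N=q^l$ with $l\geq1$, and an integer $Y\geq\tau(N)$. For $1\leq j\leq l$ put $U_j=q^{j(d+1)}Y$. Since $\tau$ is non-decreasing, the hypothesis provides polynomials $R_j$ with
$$\deg R_j\leq\kappa q^j,\qquad H_\cK(R_j)\leq\kappa q^jY,\qquad U_j/\kappa\leq a_j:=v(R_j(x))\leq U_j.$$
Put $b=\kappa q^{d+1}$. Dividing an integer of $[0,U_{j+1})$ by $a_j$ gives a quotient at most $b$ and a remainder in $[0,U_j)$. Hence every integer $a\in[0,U_l)$ can be written
$$a=\sum_{j=1}^{l-1}b_ja_j+a',\qquad0\leq b_j\leq b,\qquad0\leq a'<U_1.$$
By the Riemann--Roch theorem, some $y_{a'}\in\cK$ has a pole of order exactly $2g+U_1-a'$ at $w$, and no other pole. The polynomial $S_a=y_{a'}\prod_{j<l}R_j^{b_j}$ then satisfies
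\begin{equation}\label{fill}
v(S_a(x))=a-2g-U_1.
\end{equation}
Set
$$\fD_1=(2g+U_1)w+b\sum_{j<l}\fD(R_j),\qquad\kappa_1=2+q^{d+1}+b\kappa.$$
Since $g\leq Y$ and $\sum_{j<l}q^j\leq N$, we have, for all $a$,
$$\deg S_a\leq\kappa_1N,\qquad\fD(S_a)\leq\fD_1,\qquad\deg\fD_1\leq\kappa_1NY.$$

Now let $P$ be as in the statement, and put $J=2\gamma(\kappa_1+1)^{d+1}+1$. We take for $N$ the least power of $q$ with $N\geq JD$, and we take
$$Y=\lceil\tau(N)+H_\cK(P)/D\rceil.$$
Then $JH_\cK(P)\leq NY$. Suppose that $v(P(x))\geq U_l$. By \eqref{fill}, the $JU_l$ nonzero elements
$$P(x)^iS_a(x)\qquad(0\leq i<J,\quad0\leq a<U_l)$$
have distinct valuations. They are therefore linearly independent over $F$. They are values of polynomials of degree at most $(\kappa_1+1)N$ with coefficients in $\cL(\fD_1+J\fD(P))$, and this divisor has degree at most $(\kappa_1+1)NY$. Since $x$ has type $(d,\gamma)$, we get
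$$JU_l\leq\gamma(\kappa_1+1)^{d+1}N^{d+1}(Y+1)\leq2\gamma(\kappa_1+1)^{d+1}U_l,$$
contrary to the choice of $J$. Hence
$$v(P(x))<N^{d+1}Y\leq(qJD)^{d+1}\Big(2\tau(qJD)+\frac{H_\cK(P)}D\Big).$$
This proves Theorem \ref{crit} with $c=2(qJ)^{d+1}$.\qed

\end{document}
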